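\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Vt}{\widetilde{\mathcal{V}}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Cp}{\mathcal{C}}
\newcommand{\dom}{\operatorname{dom}}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title[Kato square root problem with general boundary conditions]{Kato square root problem with general boundary conditions: elliptic systems of higher order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Kato square root estimate for elliptic systems of order $2m$ with bounded measurable coefficients is known in the whole space. The published results on domains concern $m=1$, and they ask for regularity of the set carrying the Dirichlet condition. We prove the estimate for every $m$ and for every boundary condition which is local and admits Sobolev extensions. This covers the Dirichlet problem of any order on any open set, and Neumann, mixed and hinged conditions on any extension domain. The proof is a local $Tb$ argument with $L^2$ test functions, in which a non-doubling matrix valued capacity takes the place of the measure. Its main step is a twisted martingale inequality that needs no stopping times.
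\end{abstract}

\maketitle

\section{Introduction}
This paper identifies the domain of the square root of a divergence form elliptic system of arbitrary order on an open set. The coefficients are only bounded and measurable, and the set carrying the boundary condition need not have any regularity. For orders above two we know of no published result with such coefficients except in the whole space.

The setting is as follows. Let $n,m,N \ge 1$ and let $O \subset \R^n$ be open and non-empty. Functions take values in $\C^N$, except for cut-offs and weights. A boundary condition is a closed subspace $\V$ with $H^m_0(O) \subset \V \subset H^m(O)$. We call $\V$ \emph{local} if $\eta u \in \V$ whenever $u \in \V$ and $\eta \in C^\infty_c(\R^n)$. We say that $\V$ has the \emph{extension property} if there is a constant $C_E$ such that for every $u \in \V$ and $0 < t \le 1$ some $U \in H^m(\R^n)$ satisfies $U|_O = u$ and
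\begin{equation}\label{eq:ext}
\|U\|_{L^2} + t^m\|\nabla^m U\|_{L^2} \le C_E\big(\|u\|_{L^2(O)} + t^m\|u\|_{H^m(O)}\big).
\end{equation}
We are given measurable $N \times N$ matrix functions $A_{\alpha\beta}$ and the form
\begin{displaymath}
B(u,v) = \sum_{|\alpha|,|\beta| \le m} \int_O A_{\alpha\beta}\partial^\beta u \cdot \overline{\partial^\alpha v}\,dx, \qquad u,v \in \V.
\end{displaymath}
For some $\kappa > 0$ we assume that
\begin{equation}\label{eq:gard}
\|A_{\alpha\beta}\|_{L^\infty} \le \kappa^{-1} \qquad \textup{and} \qquad \operatorname{Re} B(u,u) \ge \kappa\|u\|_{H^m(O)}^2, \quad u \in \V.
\end{equation}
Let $L$ be the maximal accretive operator in $L^2(O)$ associated with $B$.

\begin{thm}\label{thm:main}
Suppose that $\V$ is local and has the extension property, and that \eqref{eq:gard} holds. Then $\dom L^{1/2} = \V$ and
\begin{displaymath}
\|L^{1/2}u\|_{L^2(O)} \sim \|u\|_{H^m(O)}, \qquad u \in \V,
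\end{displaymath}
with constants depending only on $n$, $m$, $N$, $\kappa$ and $C_E$.
\end{thm}

By an extension domain we mean a connected open set $O$ with a bounded extension operator $H^m(O) \to H^m(\R^n)$. Bounded Lipschitz domains and the $(\varepsilon,\delta)$-domains of Jones \cite{Jo} are examples.

\begin{cor}\label{cor:main}
Under \eqref{eq:gard} we have $\dom L^{1/2} = \V$, with equivalent norms, in each of the following cases.
\begin{enumerate}
\item $O$ is any open set and $\V = H^m_0(O)$.
\item $O$ is an extension domain and $\V$ is any local boundary condition.
\item $O$ is open and coincides with an extension domain near each point of a compact set $\Gamma \subset \partial O$, the set $F \subset \partial O$ is closed and contains $\partial O \setminus \Gamma$, and $\V$ is the closure of $C^\infty_c(\R^n \setminus F)|_O$ in $H^m(O)$.
\end{enumerate}
In case \textup{(1)}, suppose instead that $B$ only has terms with $|\alpha| = |\beta| = m$, bounded by $\kappa^{-1}$, and that $\operatorname{Re}B(u,u) \ge \kappa\|\nabla^m u\|_{L^2}^2$. Then $\|L^{1/2}u\|_{L^2} \sim \|\nabla^m u\|_{L^2}$ with constants depending only on $n$, $m$, $N$ and $\kappa$.
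\end{cor}

Case (2) contains the Neumann condition and the hinged plate condition $H^2(O) \cap H^1_0(O)$. It also allows each component of $u$ to vanish to its own order on its own closed subset of $\partial O$.

The closest earlier results are those of Auscher, Hofmann, McIntosh and Tchamitchian \cite{AHMT}, who treat all $m$ for $O = \R^n$, and of Bechtel, Egert and Haller-Dintelmann \cite{BEH}, who treat $m=1$ when the Dirichlet part is Ahlfors--David regular and $O$ is locally uniform near the rest of the boundary. We use neither theorem. Higher order brings difficulties of its own. A Lipschitz boundary cannot be flattened, and functions in $H^m$ cannot be truncated. Moreover, in a given cube the boundary condition may exclude some polynomials, charge a small price for others, and ignore the rest. So the cubes do not divide into those that see the boundary and those that do not.

We next describe the proof and the sources of its ideas. One step has a parallel in the local $Tb$ theorem of Lacey and Martikainen \cite{LM}. They show that test functions with only $L^2$ bounds control a paraproduct even when the measure is not doubling. The tool is an inequality for twisted martingales, in which an average $\langle h \rangle_Q$ is divided by the average $\langle b \rangle_Q$ of a test function. We prove an analogous inequality in a situation where the averages are polynomials of degree at most $m$ and the measure is a quadratic form on these polynomials. This form is a capacity: it measures how hard it is to approximate a polynomial by elements of $\V$. It has no doubling property, and its eigenvalues can be of very different sizes.

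The square function of $L$ is first reduced to a paraproduct by a martingale version of Dorronsoro's theorem \cite{Do}. In place of random dyadic grids we use a random walk with shrinking steps. It provides smooth nested partitions of unity, with which polynomials can be glued in $H^m$. We define the capacity by backward recursion along this walk, and gluing turns a polynomial of small capacity into a function of small energy. A resolvent of $L$ then turns this function into a test function, as in \cite{AHLMT}.

The stopping times of \cite{LM} do not seem suited to a matrix valued measure. We prove our twisted inequality, Proposition \ref{prop:twisted}, with a Bellman function instead. It contains a parameter, and the twist is removed at the end because the dependence on this parameter is rational of bounded degree. That last device is adapted from the proof of the matrix Carleson embedding theorem by Culiuc and Treil \cite{CT}.

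We close with some history. The problem goes back to Kato \cite{Ka} and Lions \cite{Li}, and McIntosh \cite{Mc72} showed that it has a negative answer for abstract forms. The second order case in $\R^n$ was solved by Auscher, Hofmann, Lacey, McIntosh and Tchamitchian \cite{AHLMT} through a local $Tb$ theorem. Such theorems originate with Christ \cite{Ch}, and their non-homogeneous theory with Nazarov, Treil and Volberg \cite{NTV}.

For $m = 1$, Lipschitz domains were treated by Auscher and Tchamitchian \cite{AT}, and mixed conditions by Axelsson, Keith and McIntosh \cite{AKM} and by Egert, Haller-Dintelmann and Tolksdorf \cite{EHT}. The result of \cite{BEH} was extended to componentwise Dirichlet parts in \cite{BHSTW}, and Robin conditions are studied in \cite{BR}. The preprint arXiv:1902.01101 addresses $m=1$ on arbitrary domains, but the later paper \cite{BEH} records the problem on general open sets as open. We make no claim about boundary conditions without the extension property.

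\section{Beginning of the proof}
Implicit constants depend only on $n$, $m$, $N$, $\kappa$ and $C_E$. We write
\begin{displaymath}
R_t = (1+t^{2m}L)^{-1}, \qquad S_t = 1 - R_t = t^{2m}LR_t.
\end{displaymath}
By McIntosh's theorem \cite{Mc86} (see also \cite[Chapter 7]{Ha}), an injective maximal accretive operator $L$ in a Hilbert space satisfies $\|h\|^2 \sim \int_0^\infty \|(sL)^{1/2}(1+sL)^{-1}h\|^2\,ds/s$ with absolute constants. With $h = L^{1/2}u$ and $s = t^{2m}$ this gives
\begin{displaymath}
\|L^{1/2}u\|_{L^2}^2 \sim \int_0^\infty t^{-2m}\|S_tu\|_{L^2}^2\,\frac{dt}{t}, \qquad u \in \dom L.
\end{displaymath}
It is enough to show that, for the constant $\varepsilon$ of Lemma \ref{lem:res} below,
\begin{equation}\label{eq:goal}
\int_0^\varepsilon t^{-2m}\|S_tu\|_{L^2}^2\,\frac{dt}{t} \lesssim \|u\|_{H^m(O)}^2, \qquad u \in \V.
\end{equation}
Indeed, the range $t > \varepsilon$ is trivial because $\|S_t\| \le 2$. As $\dom L$ is dense in $\V$, we get $\V \subset \dom L^{1/2}$ and $\|L^{1/2}u\|_{L^2} \lesssim \|u\|_{H^m(O)}$. The same holds for $L^*$. For $u \in \dom L$ we then have
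\begin{displaymath}
\kappa\|u\|_{H^m(O)}^2 \le |\langle L^{1/2}u, (L^*)^{1/2}u\rangle| \lesssim \|L^{1/2}u\|_{L^2}\|u\|_{H^m(O)},
\end{displaymath}
and the theorem follows since $\dom L$ is a core for $L^{1/2}$.

Let $\Vt = \{U \in H^m(\R^n) \colon U|_O \in \V\}$. This is a closed subspace. By locality and a cut-off argument, $\V$ and $\Vt$ are stable under multiplication by smooth functions that are bounded together with their derivatives. Interpolation in $\R^n$ shows that the extension in \eqref{eq:ext} satisfies
\begin{equation}\label{eq:ext2}
\sum_{|\alpha| \le m} t^{|\alpha|}\|\partial^\alpha U\|_{L^2} \lesssim \|u\|_{L^2(O)} + t^m\|u\|_{H^m(O)}.
\end{equation}

\subsection{The random walk}
Let $Y, Y_1, Y_2, \ldots$ be independent random vectors in $\R^n$ with density $g(y) = c\exp(-\sqrt{1+|y|^2})$, and let $\rho$ be the density of $\sum_{i \ge 1}2^{-i}Y_i$. It is the convolution of a dilate of $g$ with a probability measure. Hence $\rho$ is smooth, positive and bounded, and
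\begin{equation}\label{eq:rho}
|\partial^\alpha \rho| \lesssim \rho, \qquad |\alpha| \le m+1.
\end{equation}
In particular $\rho$ is comparable to a constant on each ball of radius one. All moments of $\rho$ are finite. Both $g$ and $\rho$ are log-concave, and every log-concave probability density $\sigma$ satisfies a Poincar\'e inequality \cite{Bo}:
\begin{equation}\label{eq:poin}
\int \Big|f - \int f\sigma\Big|^2\sigma \le C_\sigma \int |\nabla f|^2\sigma.
\end{equation}

For $x \in \R^n$ and integers $j \ge 0$ we set $\rho_{x,j}(y) = 2^{jn}\rho(2^j(y-x))$ and
\begin{gather*}
\|f\|_{x,j}^2 = \int |f|^2\rho_{x,j}, \qquad \|f\|_{H^m(x,j)}^2 = \sum_{|\alpha| \le m}\|\partial^\alpha f\|_{x,j}^2, \\
[f]_{x,j}^2 = \sum_{|\alpha| \le m} 4^{j(m-|\alpha|)}\|\partial^\alpha f\|_{x,j}^2.
\end{gather*}
If $f$ is only defined in $O$, the integrals are taken over $O$. Note that $\|f\|_{H^m(x,j)} \le [f]_{x,j}$.

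The \emph{walk started from $(x,k)$} is $X_j = x + \sum_{k < i \le j}2^{-i}Y_i$, $j \ge k$. We write $X$ for its limit and $\E_j$ for the conditional expectation given $Y_{k+1}, \ldots, Y_j$. Along the walk we shorten the index $(X_j,j)$ to $j$, as in $\rho_j$, $\|f\|_j$ and $[f]_j$. Given the steps up to $j$, the point $X$ has density $\rho_j$. Therefore
\begin{equation}\label{eq:tower}
\E_j\rho_i(y) = \rho_j(y), \qquad \E_j|f(X)|^2 = \E_j\|f\|_i^2 = \|f\|_j^2, \qquad i \ge j,
\end{equation}
where $f$ may depend on the steps up to $j$.

\subsection{Weighted resolvent bounds}
The following is a version of the perturbation argument of Davies \cite{Da}.
\begin{lem}\label{lem:res}
There is $\varepsilon \in (0,1)$ such that for $x \in \R^n$, $j \ge 0$ and $0 < t \le \varepsilon 2^{-j}$ we have
\begin{align*}
\|R_tf\|_{x,j} &\lesssim \|f\|_{x,j}, && f \in L^2(O), \\
\sum_{|\alpha| \le m}t^{|\alpha|}\|\partial^\alpha S_tv\|_{x,j} &\lesssim t^m\|v\|_{H^m(x,j)}, && v \in \V.
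\end{align*}
\end{lem}
\begin{proof}
The function $z = R_tf + S_tv \in \V$ satisfies
\begin{displaymath}
\langle z,\varphi\rangle + t^{2m}B(z,\varphi) = \langle f,\varphi\rangle + t^{2m}B(v,\varphi), \qquad \varphi \in \V.
\end{displaymath}
Put $w = \rho_{x,j}^{1/2}$, $\zeta = wz \in \V$ and $I = \|\zeta\|_{L^2} + t^m\|\zeta\|_{H^m(O)}$. By \eqref{eq:ext2} we have $t^{|\alpha|}\|\partial^\alpha\zeta\|_{L^2} \lesssim I$ for $|\alpha| \le m$. By \eqref{eq:rho} we have $|\partial^\alpha w^{\pm 1}| \lesssim (\varepsilon/t)^{|\alpha|}w^{\pm 1}$. The Leibniz rule gives
\begin{displaymath}
\|w\partial^\alpha z - \partial^\alpha\zeta\|_{L^2} + \|w^{-1}\partial^\alpha(w\zeta) - \partial^\alpha\zeta\|_{L^2} \lesssim \varepsilon t^{-|\alpha|}I, \qquad |\alpha| \le m.
\end{displaymath}
Thus $t^{2m}|B(z,w\zeta) - B(\zeta,\zeta)| \lesssim \varepsilon I^2$. Taking $\varphi = w\zeta$ and using \eqref{eq:gard} we get
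\begin{displaymath}
I^2 \lesssim \big(\|f\|_{x,j} + t^m\|v\|_{H^m(x,j)}\big)I + \varepsilon I^2.
\end{displaymath}
We fix $\varepsilon$ so that the last term can be absorbed. Since $t^{|\alpha|}\|\partial^\alpha z\|_{x,j} \lesssim I$, the two claims are the cases $v = 0$ and $f = 0$.
\end{proof}

For these $t$ the operator $S_t$ extends by density to $L^2(O,\rho_{x,j})$, a space which contains the polynomials. We define the seminorm
\begin{displaymath}
\theta_{x,j}(f) = 2^{jm}\Big(\int_{\varepsilon 2^{-j-1}}^{\varepsilon 2^{-j}}\|S_t(f|_O)\|_{x,j}^2\,\frac{dt}{t}\Big)^{1/2}.
\end{displaymath}
It depends continuously on $x$ by \eqref{eq:rho}. Lemma \ref{lem:res} gives
\begin{equation}\label{eq:theta}
\theta_{x,j}(f) \lesssim 2^{jm}\|f\|_{x,j}, \qquad \theta_{x,j}(f) \lesssim 2^{-jm}\|Lf\|_{x,j}.
\end{equation}
In the second bound we assume that $f|_O \in \dom L$ and write $Lf$ for $L(f|_O)$.

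\subsection{Martingales of polynomials}
Let $\Pol$ be the space of $\C^N$-valued polynomials of degree at most $m$, and let $d = \dim\Pol$. For $p \in \Pol$ the array $\nabla^m p$ is constant. The integrals $\int \partial^\alpha p\,\rho$, $|\alpha| \le m$, form a triangular system of coordinates on $\Pol$. By scaling,
\begin{equation}\label{eq:coord}
[p]_{x,j} \sim \sum_{|\alpha| \le m}2^{j(m-|\alpha|)}\Big|\int \partial^\alpha p\,\rho_{x,j}\Big|, \qquad p \in \Pol.
\end{equation}
If $\|f\|_{H^m(x,j)} < \infty$, let $P_{x,j}f \in \Pol$ be determined by
\begin{displaymath}
\int \partial^\alpha(f - P_{x,j}f)\,\rho_{x,j} = 0, \qquad |\alpha| \le m.
\end{displaymath}
Integration by parts with \eqref{eq:rho}, and repeated use of \eqref{eq:poin}, show respectively that
\begin{equation}\label{eq:P}
[P_{x,j}f]_{x,j} \lesssim 2^{jm}\|f\|_{x,j}, \qquad [f - P_{x,j}f]_{x,j} \lesssim \|\nabla^m f\|_{x,j}.
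\end{equation}

\begin{lem}\label{lem:mart}
Let $f \in H^m(\R^n)$ and start the walk from $(x,k)$. Then $\nabla^m P_jf$ is a martingale and
\begin{displaymath}
\E\sum_{j \ge k}\Big([P_{j+1}f - P_jf]_{j+1}^2 + 4^{jm}\|f - P_jf\|_j^2\Big) \lesssim \|\nabla^m f\|_{x,k}^2.
\end{displaymath}
\end{lem}
\begin{proof}
We have $\nabla^m P_jf = \E_j\nabla^m f(X)$, which is a martingale. Condition on the steps up to $j$ and put $\varphi_\alpha(y) = \int\partial^\alpha(f - P_jf)\rho_{y,j+1}$. Then $\partial_i\varphi_\alpha = \varphi_{\alpha+e_i}$ for $|\alpha| < m$, while for $|\alpha| \le m$
\begin{displaymath}
\E_j\varphi_\alpha(X_{j+1}) = 0, \qquad \varphi_\alpha(X_{j+1}) = \int\partial^\alpha(P_{j+1}f - P_jf)\rho_{j+1}.
\end{displaymath}
We apply \eqref{eq:poin} for the density $g$ of the step $m - |\alpha|$ times. Together with \eqref{eq:coord} this gives
\begin{displaymath}
\E_j[P_{j+1}f - P_jf]_{j+1}^2 \lesssim \E_j|\nabla^m P_{j+1}f - \nabla^m P_jf|^2.
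\end{displaymath}
Hence the numbers $d_i^2 = \E[P_if - P_{i-1}f]_i^2$ satisfy $\sum_{i > k} d_i^2 \lesssim \E|\nabla^m f(X)|^2 = \|\nabla^m f\|_{x,k}^2$.

Next, let $a_j^2 = \E|(f - P_jf)(X)|^2 = \E\|f - P_jf\|_j^2$. Then $a_j \to 0$ by \eqref{eq:P}, and $a_j \le a_{j+1} + 2^{-(j+1)m}d_{j+1}$. So $2^{jm}a_j \le \sum_{i > j}2^{-(i-j)m}d_i$, and we conclude by Young's inequality.
\end{proof}

\subsection{Splitting of the square function}
The rest of the proof of Theorem \ref{thm:main} concerns the following paraproduct estimate.
\begin{prop}\label{prop:para}
Let $U \in \Vt$ and $J \ge 1$, and start the walk from $(x,0)$. Then
\begin{displaymath}
\E\sum_{j=0}^{J-1}\theta_j(P_jU)^2 \lesssim \|U\|_{H^m(x,0)}^2.
\end{displaymath}
\end{prop}
To see that this suffices, let $u \in \V$ and let $U$ be its extension with $t=1$. By \eqref{eq:theta} we have $\theta_j(u) \lesssim \theta_j(P_jU) + 2^{jm}\|U - P_jU\|_j$. Proposition \ref{prop:para} and Lemma \ref{lem:mart} therefore give
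\begin{displaymath}
\E\sum_{j \ge 0}\theta_{X_j,j}(u)^2 \lesssim \|U\|_{H^m(x,0)}^2.
\end{displaymath}
We integrate over the starting point $x \in \R^n$. The shift $X_j - x$ does not depend on $x$, and $\int\rho_{y,j}(z)\,dy = 1$ for every $z$. So the left-hand side becomes comparable to the integral in \eqref{eq:goal}, and the right-hand side becomes $\|U\|_{H^m(\R^n)}^2 \lesssim \|u\|_{H^m(O)}^2$.

From now on $J$ is fixed. Constants may depend on it only when this is indicated by a subscript.

\section{The capacity}
For a Hermitian form $Q$ on $\Pol$ we write $Q(p) = Q(p,p)$. At the last generation we set
\begin{displaymath}
\Cp_{x,J}(p) = \sum_{|\alpha| < m}\|\partial^\alpha p\|_{x,J}^2 + \inf_{U \in \Vt}[U - p]_{x,J}^2.
\end{displaymath}
For $j < J$ we write $x' = x + 2^{-j-1}Y$ for the position after one step, and define
\begin{displaymath}
\Cp_{x,j}(p) = \E\min_{s \in \Pol}\big\{[s]_{x',j+1}^2 + \Cp_{x',j+1}(p+s)\big\}.
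\end{displaymath}
The minimiser $s_{x,j}(p)$ depends on $Y$ and is linear in $p$. The forms $\Cp_{x,j}$ are Hermitian, non-negative and Borel in $x$. We also need the seminorm
\begin{displaymath}
D_{x,j}(p) = \big(\E[s_{x,j}(p)]_{x',j+1}^2\big)^{1/2}, \qquad j < J,
\end{displaymath}
which is the cost of the first correction. By \eqref{eq:tower} we have $\E[p]_{x',j+1}^2 \le 4^m[p]_{x,j}^2$. The choice $s = -p$ thus shows that $D_{x,j}(p)^2 \le \Cp_{x,j}(p) \lesssim [p]_{x,j}^2$. The last bound also holds for $j = J$, by the choice $U = 0$.

\begin{lem}\label{lem:flux}
For $j < J$ and $p, r \in \Pol$ we have $|\Cp_{x,j}(p,r)| \lesssim D_{x,j}(p)[r]_{x,j}$.
\end{lem}
\begin{proof}
Write $s = s_{x,j}$, and let $[\cdot,\cdot]$ be the inner product of $[\cdot]_{x',j+1}$. Minimality means that $[s(p),h] + \Cp_{x',j+1}(p + s(p),h) = 0$ for all $h \in \Pol$. With $h = r + s(r)$ we get
\begin{displaymath}
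\Cp_{x,j}(p,r) = \E\big\{[s(p),s(r)] + \Cp_{x',j+1}(p+s(p),r+s(r))\big\} = -\E[s(p),r].
\end{displaymath}
It remains to apply the Cauchy--Schwarz inequality.
\end{proof}

The next lemma is a Hardy inequality for $\Vt$.
\begin{lem}\label{lem:hardy}
Let $f \in \Vt$ and start the walk from $(x,k)$, $k < J$. Then
\begin{displaymath}
\E\,\Cp_J(P_Jf) + \E\sum_{j=k}^{J-1}D_j(P_jf)^2 \lesssim \|f\|_{H^m(x,k)}^2.
\end{displaymath}
\end{lem}
\begin{proof}
Taking $U = f$ in the definition of $\Cp_J$ and using \eqref{eq:P} we find that $\Cp_J(P_Jf) \lesssim \|f\|_{H^m(X_J,J)}^2$. By \eqref{eq:tower} this bounds the first term.

Put $\Delta_j = P_{j+1}f - P_jf$. At the point $s = \Delta_j$, the quadratic function $s \mapsto [s]_{j+1}^2 + \Cp_{j+1}(P_jf + s)$ exceeds its minimum by at least $[\Delta_j - s_j(P_jf)]_{j+1}^2$. Hence
\begin{displaymath}
\E\,\Cp_j(P_jf) + \E[\Delta_j - s_j(P_jf)]_{j+1}^2 \le \E[\Delta_j]_{j+1}^2 + \E\,\Cp_{j+1}(P_{j+1}f).
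\end{displaymath}
We sum over $j$. By Lemma \ref{lem:mart} and the first part of the proof, the sums of $\E[\Delta_j]_{j+1}^2$ and of $\E[\Delta_j - s_j(P_jf)]_{j+1}^2$ are both dominated by $\|f\|_{H^m(x,k)}^2$. The triangle inequality finishes the proof.
\end{proof}

The recursion treats different paths of the walk independently. We now show that their polynomials can nevertheless be glued into a single function.
\begin{prop}\label{prop:glue}
Let $k < J$, $x \in \R^n$ and $p \in \Pol$. Then
\begin{displaymath}
\sum_{|\alpha| < m}\|\partial^\alpha p\|_{x,k}^2 \lesssim \Cp_{x,k}(p),
\end{displaymath}
and there is $U \in \Vt$ with $[U - p]_{x,k}^2 \lesssim \Cp_{x,k}(p)$.
\end{prop}
\begin{proof}
We may assume that $p \ne 0$. Write $\Cp = \Cp_{x,k}(p)$ and start the walk from $(x,k)$. Let $p_k = p$ and $p_j = p_{j-1} + \sigma_j$ for $k < j \le J$, where $\sigma_j = s_{j-1}(p_{j-1})$ is the minimiser. With $d_j^2 = \E[\sigma_j]_j^2$ we have
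\begin{displaymath}
\Cp = \sum_{j=k+1}^J d_j^2 + \E\,\Cp_J(p_J).
\end{displaymath}
For $|\alpha| < m$ we have $\E|\partial^\alpha\sigma_j(X)|^2 \le 4^{-j}d_j^2$ and $\E|\partial^\alpha p_J(X)|^2 \le \Cp$. Since $p = p_J - \sum_j\sigma_j$, the first claim follows. In particular $\Cp > 0$.

Choose $U_J$ measurably from a countable dense subset of $\Vt$, depending only on the steps up to $J$, so that $[U_J - p_J]_J^2 \le \Cp_J(p_J) + \Cp$. Then $\sigma_* = U_J - p_J$ satisfies $\E[\sigma_*]_J^2 \le 2\Cp$. Define $U$ by
\begin{displaymath}
\rho_{x,k}U = \E(\rho_JU_J).
\end{displaymath}
The right-hand side is a Bochner integral in $\Vt$, because $\|\rho_JU_J\|_{H^m(\R^n)} \lesssim_J [U_J]_J$ and $\E[U_J]_J^2 < \infty$. By \eqref{eq:tower}, the function $r = U - p$ satisfies
\begin{displaymath}
\rho_{x,k}r = \sum_{j=k+1}^J\E(\rho_j\sigma_j) + \E(\rho_J\sigma_*).
\end{displaymath}

Fix $|\alpha| \le m$ and put $\varphi_j = \rho_j^{-1}\partial^\alpha(\rho_j\sigma_j)$, $\varphi_* = \rho_J^{-1}\partial^\alpha(\rho_J\sigma_*)$ and $\Psi = \sum_j\varphi_j(X) + \varphi_*(X)$. For $h \in C^\infty_c(\R^n)$ we have $\int\partial^\alpha(\rho_{x,k}r)\cdot\overline{h} = \E(\Psi\cdot\overline{h(X)})$ and $\E|h(X)|^2 = \|h\|_{x,k}^2$. By duality,
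\begin{displaymath}
\|\rho_{x,k}^{-1}\partial^\alpha(\rho_{x,k}r)\|_{x,k}^2 \le \E|\Psi|^2.
\end{displaymath}
We claim that $\E|\Psi|^2 \lesssim 4^{-k(m-|\alpha|)}\Cp$. From \eqref{eq:rho} we get
\begin{displaymath}
\E|\varphi_j(X)|^2 \lesssim 4^{-j(m-|\alpha|)}d_j^2, \qquad \E|\varphi_*(X)|^2 \lesssim 4^{-J(m-|\alpha|)}\Cp.
\end{displaymath}
For $|\alpha| < m$ the claim now follows from the triangle inequality.

For $|\alpha| = m$ we use orthogonality. We have $\E_i\varphi_i(X) = \int\partial^\alpha(\rho_i\sigma_i) = 0$. As $\sigma_j$ is a polynomial of degree at most $m$, we also have $\E|\nabla\varphi_j(X)|^2 \lesssim 4^jd_j^2$. If $j < i$, then \eqref{eq:poin} for the density $\rho_i$ yields
\begin{align*}
\big|\E\big(\varphi_j(X)\cdot\overline{\varphi_i(X)}\big)\big| &= \big|\E\big((\varphi_j(X) - \E_i\varphi_j(X))\cdot\overline{\varphi_i(X)}\big)\big| \\
&\lesssim 2^{-i}\big(\E|\nabla\varphi_j(X)|^2\big)^{1/2}d_i \lesssim 2^{j-i}d_jd_i.
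\end{align*}
Thus $\E|\sum_j\varphi_j(X)|^2 \lesssim \sum_jd_j^2 \le \Cp$, and the claim is proved.

The Leibniz rule for $r = \rho_{x,k}^{-1}(\rho_{x,k}r)$ now gives $[r]_{x,k}^2 \lesssim \Cp$. Finally, let $\eta \in C^\infty_c(\R^n)$ equal one near the origin. The functions $\eta(\cdot/R)U$ belong to $\Vt$, since $\rho_{x,k}U$ does. They converge to $U$ in the norm $[\cdot]_{x,k}$ as $R \to \infty$. We replace $U$ by one of them with $R$ large.
\end{proof}

\section{The test functions}
\subsection{Construction}
\begin{lem}\label{lem:test}
Let $k < J$, $x \in \R^n$, $p \in \Pol$ and $0 < \delta \le \varepsilon$. Put $a = |\nabla^m p| + \Cp_{x,k}(p)^{1/2}$. There is $b \in \Vt$ with $b|_O \in \dom L$ such that
\begin{enumerate}
\item $\|b\|_{H^m(x,k)} \lesssim a$;
\item $2^{km}\|b - p\|_{x,k} \lesssim \Cp_{x,k}(p)^{1/2} + \delta^m a$;
\item $2^{-km}\|Lb\|_{x,k} \lesssim \delta^{-m}a$.
\end{enumerate}
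The implicit constants do not depend on $\delta$.
\end{lem}
\begin{proof}
Take $U$ from Proposition \ref{prop:glue}. The two estimates there give $\|U\|_{H^m(x,k)} \lesssim a$. Let $t = \delta 2^{-k}$ and $z = S_t(U|_O) \in \V$. By Lemma \ref{lem:res},
\begin{equation}\label{eq:z}
\sum_{|\alpha| \le m}t^{|\alpha|}\|\partial^\alpha z\|_{x,k} \lesssim t^ma.
\end{equation}

We extend $z$ without losing this bound. Choose smooth functions $\eta_i$ with $\sum_i\eta_i^2 = 1$ and $|\partial^\alpha\eta_i| \lesssim t^{-|\alpha|}$, whose supports have bounded overlap and diameter $\lesssim t$. Let $Z_i$ be an extension of $\eta_iz \in \V$ given by \eqref{eq:ext} for this $t$. By \eqref{eq:ext2},
\begin{displaymath}
\sum_{|\alpha| \le m}t^{|\alpha|}\|\partial^\alpha Z_i\|_{L^2} \lesssim \sum_{|\alpha| \le m}t^{|\alpha|}\|\partial^\alpha z\|_{L^2(O \cap \operatorname{spt}\eta_i)}.
\end{displaymath}
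So $Z = \sum_i\eta_iZ_i$ belongs to $H^m(\R^n)$ and equals $z$ in $O$. The weight $\rho_{x,k}$ is comparable to a constant on each $\operatorname{spt}\eta_i$. Hence $Z$ satisfies \eqref{eq:z} with the norms taken over $\R^n$.

Set $b = U - Z$. Then (1) and (2) follow from the bounds for $U$ and $Z$. Moreover $b|_O = R_t(U|_O)$, so $Lb = t^{-2m}z$, and (3) follows from \eqref{eq:z}.
\end{proof}

\subsection{The testing condition}
Let $\Lambda \ge 1$ be a constant, to be fixed in Proposition \ref{prop:testing}. The form which plays the role of the measure is
\begin{displaymath}
V_{x,j}(p) = |\nabla^m p|^2 + \Lambda\Cp_{x,j}(p).
\end{displaymath}
For $j < J$ it is positive definite by Proposition \ref{prop:glue}.

A \emph{step from $p$} at $(x,j)$ is a $\Pol$-valued function $q$ of $Y$ with $\E[q]_{x',j+1}^2 < \infty$ and $\E\nabla^m q = \nabla^m p$. Its price is
\begin{displaymath}
c(p,q) = \Lambda\E[q - p]_{x',j+1}^2.
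\end{displaymath}
By Jensen's inequality and the definition of the capacity, every step satisfies
\begin{equation}\label{eq:sub}
V_{x,j}(p) \le c(p,q) + \E V_{x',j+1}(q).
\end{equation}

A second family of forms records the cheapest martingale with a given initial value, when the paraproduct is included in the cost. Let $W_{x,J} = V_{x,J}$ and, for $j < J$,
\begin{equation}\label{eq:W}
W_{x,j}(p) = \theta_{x,j}(p)^2 + D_{x,j}(p)^2 + \inf_q\big\{c(p,q) + \E W_{x',j+1}(q)\big\},
\end{equation}
where $q$ runs over the steps from $p$. The choice $q = p$ shows inductively that $W_{x,j}(p) \lesssim_{J,\Lambda} [p]_{x,j}^2$. So we are minimising a coercive quadratic functional over a closed affine subspace of a Hilbert space. The minimiser exists and is linear in $p$. A Lagrange multiplier expresses it through matrix inversions and integrals. Thus $W_{x,j}$ is a Hermitian form, Borel in $x$. By \eqref{eq:sub} and induction we have $W_{x,j} \ge V_{x,j}$.

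\begin{prop}\label{prop:testing}
One can fix $\Lambda \lesssim 1$ and $C_1 \lesssim 1$ so that the following holds. For $k < J$, $x \in \R^n$ and $p \in \Pol$ there is $\tilde p \in \Pol$ such that, with all indices equal to $(x,k)$,
\begin{displaymath}
W(\tilde p) \le C_1V(p), \qquad |V(p,p - \tilde p)| \le \tfrac12V(p) + C_1D(p)V(p)^{1/2}.
\end{displaymath}
Moreover $\theta(p)^2 \le C_1V(p)$.
\end{prop}
\begin{proof}
Let $b$ be given by Lemma \ref{lem:test} and put $\tilde p = P_{x,k}b$. We have $a \le 2V(p)^{1/2}$ and $\Cp(p) \le V(p)/\Lambda$. Since $p - \tilde p = P_{x,k}(p - b)$, the estimate \eqref{eq:P} gives
\begin{displaymath}
[p - \tilde p] \le C_0(\Lambda^{-1/2} + \delta^m)V(p)^{1/2},
\end{displaymath}
where $C_0$ depends on neither $\Lambda$ nor $\delta$. We fix these two parameters so that $C_0(\Lambda^{-1/2} + \delta^m) \le 1/2$. The second claim now follows from Lemma \ref{lem:flux} and the inequality
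\begin{displaymath}
|V(p,p - \tilde p)| \le |\nabla^m p|\,[p - \tilde p] + \Lambda|\Cp(p,p - \tilde p)|.
\end{displaymath}
The bound for $\theta(p) \le \theta(b) + \theta(p - b)$ follows from \eqref{eq:theta} and Lemma \ref{lem:test}.

For the first claim, start the walk from $(x,k)$. By Lemma \ref{lem:mart}, $P_{j+1}b$ is a step from $P_jb$. Iterating \eqref{eq:W} we obtain
\begin{displaymath}
W(\tilde p) \le \E\sum_{j=k}^{J-1}\Big(\theta_j(P_jb)^2 + D_j(P_jb)^2 + \Lambda[P_{j+1}b - P_jb]_{j+1}^2\Big) + \E V_J(P_Jb).
\end{displaymath}
By Lemmas \ref{lem:mart} and \ref{lem:hardy}, all terms except those with $\theta_j$ contribute $\lesssim \|b\|_{H^m(x,k)}^2$. By \eqref{eq:theta},
\begin{displaymath}
\theta_j(P_jb) \lesssim 2^{-jm}\|Lb\|_j + 2^{jm}\|b - P_jb\|_j.
\end{displaymath}
Using \eqref{eq:tower} and Lemma \ref{lem:mart} once more we conclude that
\begin{displaymath}
W(\tilde p) \lesssim 4^{-km}\|Lb\|_{x,k}^2 + \|b\|_{H^m(x,k)}^2 \lesssim V(p). \qedhere
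\end{displaymath}
\end{proof}

\begin{rem}
We cannot simply ask for $\tilde p = p$. If the Dirichlet boundary is dense at scales far below $2^{-k}$, then every function of moderate energy is nearly zero there, and no test function has the prescribed averages. The term with $D$ accounts for this.
\end{rem}

\section{The paraproduct}
For $j < J$ define the linear map $M_{x,j}$ on $\Pol$ by $W_{x,j}(p,r) = V_{x,j}(M_{x,j}p,r)$. It is self-adjoint with respect to $V_{x,j}$, and its eigenvalues are at least one. For $0 < \tau \le 1/2$ we define the \emph{twisted averages}
\begin{displaymath}
e^\tau_{x,j}(p) = (M_{x,j} - \tau)^{-1}p.
\end{displaymath}
Here an average is divided by a matrix built from the test functions. This resembles the quotient $\langle h\rangle_Q/\langle b\rangle_Q$ of \cite{LM}.

\subsection{A twisted martingale inequality}
\begin{prop}\label{prop:twisted}
Let $U \in \Vt$ and $0 < \tau \le 1/2$, and start the walk from $(x,0)$. Then
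\begin{displaymath}
\tau\,\E\sum_{j=0}^{J-1}\Big(\theta_j\big(e_j^\tau(P_jU)\big)^2 + D_j\big(e_j^\tau(P_jU)\big)^2\Big) \lesssim \|U\|_{H^m(x,0)}^2.
\end{displaymath}
\end{prop}
\begin{proof}
Any non-negative Hermitian form $Q$ is convex and homogeneous of degree two, so that
\begin{equation}\label{eq:conv}
Q(f + \tau h) \le (1-\tau)^{-1}Q(f) + \tau Q(h) \le 2Q(f) + \tau Q(h).
\end{equation}
For $j \le J$ consider the Bellman function
\begin{displaymath}
\Phi_{x,j}(p) = \sup_{e \in \Pol}\big\{V_{x,j}(p + \tau e) - \tau W_{x,j}(e)\big\}.
\end{displaymath}
Since $W \ge V$, we have $0 \le \Phi_{x,j} \le 2V_{x,j}$ by \eqref{eq:conv}. The expression in braces equals
\begin{displaymath}
V(p) + 2\tau\operatorname{Re}V(p,e) - \tau V((M - \tau)e,e).
\end{displaymath}
For $j < J$ the supremum is therefore attained at $e = e^\tau_{x,j}(p)$.

Fix this $e$. Let $q$ be any step from $p$, and let $e'$ be the step from $e$ which attains the infimum in \eqref{eq:W}. Then $q + \tau e'$ is a step from $p + \tau e$. By \eqref{eq:sub} and \eqref{eq:conv},
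\begin{displaymath}
V_{x,j}(p + \tau e) \le 2c(p,q) + \tau c(e,e') + \E V_{x',j+1}(q + \tau e').
\end{displaymath}
From this we subtract the identity
\begin{displaymath}
\tau W_{x,j}(e) = \tau\big(\theta_{x,j}(e)^2 + D_{x,j}(e)^2\big) + \tau c(e,e') + \tau\E W_{x',j+1}(e').
\end{displaymath}
The terms $\tau c(e,e')$ cancel, and we are left with
\begin{displaymath}
\Phi_{x,j}(p) + \tau\big(\theta_{x,j}(e)^2 + D_{x,j}(e)^2\big) \le 2c(p,q) + \E\Phi_{x',j+1}(q).
\end{displaymath}

We apply this along the walk with $p = P_jU$ and $q = P_{j+1}U$, take expectations and sum over $j$. The terms with $\Phi$ telescope. Thus the left-hand side in the statement is at most
\begin{displaymath}
2\Lambda\,\E\sum_{j=0}^{J-1}[P_{j+1}U - P_jU]_{j+1}^2 + 2\,\E V_J(P_JU).
\end{displaymath}
By Lemmas \ref{lem:mart} and \ref{lem:hardy} this is dominated by $\|U\|_{H^m(x,0)}^2$.
\end{proof}

\subsection{Removing the twist}
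The testing condition enters only through the following fact of linear algebra. Let $\tau_i = 1/(i+1)$ for $i = 1, \ldots, d$.
\begin{lem}\label{lem:untwist}
For $j < J$, $x \in \R^n$ and $p \in \Pol$ we have, with all indices equal to $(x,j)$,
\begin{displaymath}
\theta(p) \lesssim D(p) + \sum_{i=1}^d\big(\theta(e^{\tau_i}(p)) + D(e^{\tau_i}(p))\big).
\end{displaymath}
\end{lem}
\begin{proof}
Put $K = 16C_1$, and let $\Pol_{\textup{large}}$ be the span of the eigenvectors of $M$ with eigenvalue larger than $K$. We first show that
\begin{equation}\label{eq:large}
\theta(\varphi) \lesssim D(\varphi), \qquad \varphi \in \Pol_{\textup{large}}.
\end{equation}
Let $\tilde\varphi$ be given by Proposition \ref{prop:testing}. We have $W(M^{-1}\varphi) = V(\varphi,M^{-1}\varphi) \le V(\varphi)/K$. Hence
\begin{displaymath}
|V(\varphi,\tilde\varphi)| = |W(M^{-1}\varphi,\tilde\varphi)| \le (C_1/K)^{1/2}V(\varphi) = \tfrac14V(\varphi).
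\end{displaymath}
It follows that
\begin{displaymath}
V(\varphi) \le |V(\varphi,\tilde\varphi)| + |V(\varphi,\varphi - \tilde\varphi)| \le \tfrac34V(\varphi) + C_1D(\varphi)V(\varphi)^{1/2}.
\end{displaymath}
So $V(\varphi)^{1/2} \le 4C_1D(\varphi)$, and \eqref{eq:large} follows from $\theta(\varphi)^2 \le C_1V(\varphi)$.

Now let $\mu_1, \ldots, \mu_l$ be the eigenvalues of $M$ in $[1,K]$, where $0 \le l \le d$. We expand in partial fractions:
\begin{displaymath}
\prod_{i=1}^l\frac{\mu - \mu_i}{\mu - \tau_i} = 1 + \sum_{i=1}^l\frac{c_i}{\mu - \tau_i}, \qquad c_i = \frac{\prod_{h=1}^l(\tau_i - \mu_h)}{\prod_{h \le l,\, h \ne i}(\tau_i - \tau_h)}.
\end{displaymath}
Here $|c_i| \lesssim 1$. This rational function vanishes at $\mu_1, \ldots, \mu_l$. Evaluating it at $M$ we see that
\begin{displaymath}
\varphi = p + \sum_{i=1}^lc_ie^{\tau_i}(p) \in \Pol_{\textup{large}}.
\end{displaymath}
Since $\theta$ and $D$ are seminorms, \eqref{eq:large} gives
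\begin{displaymath}
\theta(p) \lesssim D(\varphi) + \sum_{i=1}^l\theta(e^{\tau_i}(p)) \lesssim D(p) + \sum_{i=1}^l\big(\theta(e^{\tau_i}(p)) + D(e^{\tau_i}(p))\big). \qedhere
\end{displaymath}
\end{proof}

Apply Lemma \ref{lem:untwist} with $p = P_jU$, square, sum over $j < J$ and take expectations. The terms $D_j(P_jU)$ are controlled by Lemma \ref{lem:hardy}. The remaining terms are controlled by Proposition \ref{prop:twisted} with $\tau = \tau_1, \ldots, \tau_d$. This proves Proposition \ref{prop:para}, and with it Theorem \ref{thm:main}.

\section{The boundary conditions}
It remains to prove Corollary \ref{cor:main}. In all three cases $\V$ is local, so we only have to check \eqref{eq:ext}.

\subsection{Dirichlet conditions}
Extension by zero gives \eqref{eq:ext} with $C_E = 1$.

Suppose now that $B$ is homogeneous, and let $\lambda > 0$. A dilation turns $\lambda + L$ into $\lambda(1 + L')$, where $L'$ is an operator of the same kind on the dilated set. By interpolation in $H^m_0$, the form of $1 + L'$ satisfies \eqref{eq:gard} with a constant depending only on $n$, $m$ and $\kappa$. Since Theorem \ref{thm:main} is uniform in the open set, we get $\dom(\lambda + L)^{1/2} = H^m_0(O)$ and
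\begin{displaymath}
\|(\lambda + L)^{1/2}u\|_{L^2} \sim \|\nabla^m u\|_{L^2} + \lambda^{1/2}\|u\|_{L^2}.
\end{displaymath}
For a maximal accretive $L$ one has $\dom(\lambda + L)^{1/2} = \dom L^{1/2}$, and $(\lambda + L)^{1/2}u \to L^{1/2}u$ on this domain as $\lambda \to 0$ \cite[Section 3.1]{Ha}. The homogeneous estimate follows.

\subsection{Extension domains}
We verify \eqref{eq:ext} for all $u \in H^m(O)$. By a theorem of Haj{\l}asz, Koskela and Tuominen \cite{HKT}, an extension domain satisfies $|O \cap B(y,t)| \ge c\,t^n$ for all $y \in O$ and $0 < t \le 1$, with some $c > 0$. In this subsection and the next, constants may depend on $O$.

Let $U_0$ be an extension of $u$ with $\|U_0\|_{H^m} \lesssim \|u\|_{H^m(O)}$. Let $B_i$ be the balls of radius $t$ centred at the points of a maximal $t$-separated subset of $O$. On $3B_i$ we approximate $U_0$ by a polynomial of degree less than $m$, using the Poincar\'e inequality. The $L^2(3B_i)$ norm of such a polynomial is dominated by its $L^2(O \cap B_i)$ norm, since $|O \cap B_i| \gtrsim |B_i|$. Therefore
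\begin{displaymath}
\sum_{|\alpha| \le m}t^{|\alpha|}\|\partial^\alpha U_0\|_{L^2(3B_i)} \lesssim \|u\|_{L^2(O \cap B_i)} + t^m\|\nabla^m U_0\|_{L^2(3B_i)}.
\end{displaymath}
Choose $\eta$ with $\eta = 1$ on $O$, $\operatorname{spt}\eta \subset \bigcup_i3B_i$ and $|\partial^\alpha\eta| \lesssim t^{-|\alpha|}$. The balls $3B_i$ have bounded overlap, so $U = \eta U_0$ satisfies \eqref{eq:ext}.

\subsection{Mixed conditions}
Cover $\Gamma$ by open sets $G_1, \ldots, G_l$ such that $O \cap G_i = O_i \cap G_i$ for extension domains $O_i$. Choose $\eta_i \in C^\infty_c(G_i)$ so that $\eta_0 = 1 - \sum_{i \ge 1}\eta_i$ vanishes near $\Gamma$.

If $u \in \V$, then $\eta_0u \in H^m_0(O)$, because $\partial O \subset F \cup \Gamma$. We extend this piece by zero. For $i \ge 1$ we regard $\eta_iu$ as an element of $H^m(O_i)$ and extend it as in the previous subsection. We then multiply the extension by a fixed function in $C^\infty_c(G_i)$ which equals one on $\operatorname{spt}\eta_i$. The sum of these $l+1$ functions extends $u$ and satisfies \eqref{eq:ext}. This finishes the proof of Corollary \ref{cor:main}.

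\end{document}
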